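\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gdiv}{div}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\ess}{\widehat{\mu}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Y}{\mathcal{Y}}

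\title{\textbf{The sharp Bogomolov bound for split rational maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
Let $f_1,\dots,f_n$ be rational maps of degree at least two over $\Qb$, at most one of which is a power, Chebyshev or Latt\`es map. We prove that the canonical height has essential minimum at least $c\,(\deg V)^{-1/\codim V}$ on every transverse subvariety $V\subsetneq(\PP^1)^n$, where $c>0$ depends only on the maps. This is optimal up to the value of $c$. It is the dynamical counterpart of the bound conjectured by David and Philippon for tori, and it sharpens the dynamical Bogomolov theorem of Ghioca, Nguyen and Ye. As an application we solve Lehmer's problem for the dynamical Mahler measure of irreducible polynomials in two or more variables.
\end{abstract}
\tableofcontents

\subsubsection*{Conventions}
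Varieties are irreducible and defined over $\Qb$. The $m$-th iterate of a rational map $f$ is written $f^m$.

The Riemann sphere and its cotangent bundle $\Omega$ carry the spherical metric. We write $\omega$ for the area form of mass one and $\|f'\|$ for the norm of the differential of $f$. We put $d^c=(2\pi i)^{-1}(\partial-\bar\partial)$, so that $dd^c\log|z|$ is the Dirac mass at $0$.

When $Z$ is given with a model over a number field $K$, the space $Z(\C)$ is the disjoint union of the $Z_\sigma(\C)$ over all $\sigma:K\hookrightarrow\C$. Integrals over $Z(\C)$ and arithmetic intersection numbers are always divided by $[K:\Q]$, so they do not change when $K$ is enlarged. The energy of a real function on a curve is $\En(\varphi)=\int d\varphi\wedge d^c\varphi$.

The notation $A\prec B$ means $A\leq cB$ for a constant $c$ depending only on $f_1,\dots,f_n$.

\section{Introduction}
Let $f_1,\dots,f_n\in\Qb(z)$ have degrees $d_1,\dots,d_n\geq2$. On $X=(\PP^1)^n$ consider the height
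\[
\hh(x)=\hh_{f_1}(x_1)+\dots+\hh_{f_n}(x_n),
\]
where $\hh_f$ is the canonical height of Call and Silverman \cite{CS}. The \emph{essential minimum} $\ess(V)$ of a subvariety $V$ is the infimum of the $\theta$ for which the points of height at most $\theta$ are Zariski dense in $V$. Degrees are taken with respect to $\mathcal O(1,\dots,1)$. A rational map is \emph{exceptional} if it is a Latt\`es map, or is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial up to sign.

Two known theorems frame our problem. The first says when the essential minimum vanishes.

\begin{theorem}[Ghioca--Nguyen--Ye \cite{GNY1}]\label{thm_GNY}
Suppose that $f_1$ and $f_2$ are not both exceptional. A curve $V\subset\PP^1\times\PP^1$ dominating both factors has $\ess(V)=0$ if and only if it is preperiodic under $(f_1^a,f_2^b)$ for some $a,b\geq1$.
\end{theorem}

The second concerns power maps, for which $\hh$ is the Weil height. It says how small a positive essential minimum can be.

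\begin{theorem}[Amoroso--David \cite{AD}]\label{thm_AD}
There are $c(n),\kappa(n)>0$ such that every subvariety $V\subsetneq\mathbb G_m^n$ lying in no translate of a proper subtorus satisfies
\[
\ess(V)\geq c(n)\,(\deg V)^{-1/\codim V}\,\bigl(\log(3\deg V)\bigr)^{-\kappa(n)}.
\]
\end{theorem}

The same inequality without the logarithm was conjectured by David and Philippon \cite{DP}. See \cite{AV} for a simpler proof of Theorem \ref{thm_AD} and \cite{Ga} for abelian varieties. These proofs rest on congruences between torsion points, which a general rational map does not provide.

On the dynamical side, Theorem \ref{thm_GNY} was extended to $(\PP^1)^n$ in \cite{GNY2}; see also \cite{MSW}. Later work has concentrated on uniformity when the maps and the subvarieties move in algebraic families \cite{MS,GT,DM}. In such a family the degree is bounded. To our knowledge, the correct dependence on the degree was not known for any non-exceptional maps. We determine it here.

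\emph{From now on, at most one of $f_1,\dots,f_n$ is exceptional.} Call a curve in $\PP^1\times\PP^1$ \emph{special} for $(f_i,f_j)$ if it dominates both factors and has essential minimum zero. Theorem \ref{thm_GNY} describes these curves, but our proofs do not use that description. Call a subvariety of $X$ \emph{transverse} if no coordinate is constant on it and none of its projections to a product of two factors is a special curve.

\begin{theorem}[Main Theorem]\label{main}
There is a constant $c=c(f_1,\dots,f_n)>0$ such that every transverse subvariety $V\subsetneq(\PP^1)^n$ satisfies
\[
\ess(V)\geq c\,(\deg V)^{-1/\codim V}.
\]
\end{theorem}

The constant does not depend on the field of definition of $V$. The bound is attained, up to a constant, in every codimension (\S\ref{sec_sharp}). For curves of small genus one can say more.

\begin{theorem}\label{thm_genus}
There is $c=c(f_1,f_2)>0$ with the following property. If $V\subset\PP^1\times\PP^1$ is a transverse curve of geometric genus $g$, whose projections have degrees $D_1$ and $D_2$, then
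\[
\ess(V)\geq c\,\frac{\min(D_1,D_2)}{g+D_1+D_2}.
\]
\end{theorem}

For hypersurfaces our results are statements of Lehmer type. Let $f\in\Z[z]$ be monic, with equilibrium measure $\mu_f$. The dynamical Mahler measure of $P\in\Z[z_1,\dots,z_n]$, studied in \cite{CLMMM}, is
\[
m_f(P)=\int\log|P|\;d\mu_f^{\otimes n}.
\]
Whether its positive values stay away from zero is, for $n=1$, the dynamical Lehmer problem \cite[Conjecture 3.25]{Si}. We settle the question for all other irreducible polynomials.

\begin{corollary}\label{cor_Lehmer}
Let $f\in\Z[z]$ be monic, non-exceptional and of degree at least two. There is $c(f)>0$ such that, for every $n$ and every irreducible $P\in\Z[z_1,\dots,z_n]$ involving at least two variables, either $m_f(P)\geq c(f)$ or $m_f(P)=0$. The second case occurs exactly when $P$ involves two variables and defines a union of special curves.
\end{corollary}

The constants are not made effective. We prove nothing about points, or about products with two exceptional factors.

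The argument runs as follows. On a curve of very small height, the arithmetic Hodge index theorem forces the pull-backs of the equilibrium measures to be very close in energy. We test them against functions of the slope of the curve, measured after applying suitable iterates. This shows that the slope stays bounded on most of the curve over a long range of iterates. But passing to later iterates multiplies the slope by a quotient of two derivatives. These are almost independent by Yuan's equidistribution theorem \cite{Yu}, and by a theorem of Zdunik \cite{Zd} their quotient is rarely bounded.

The use of energy to quantify equidistribution is familiar from Favre and Rivera-Letelier \cite{FRL} and from DeMarco, Krieger and Ye \cite{DKY}. The genus of curves of small height has been studied by Ji and Xie \cite{JX}. To reach higher codimension we count jets along a curve, in the manner of Hartshorne \cite{Ha} and Bost \cite{Bo}.

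Here is the plan. Section \ref{sec_prelim} collects what we need about heights and measures. Section \ref{sec_relations} contains the central estimate, Theorem \ref{thm_core}, and derives Theorem \ref{thm_genus} from it. The main theorem is proved in Section \ref{sec_main}. Section \ref{sec_examples} treats optimality, rational curves and Mahler measures. An inequality for conormal bundles is deferred to the Appendix.

\section{Canonical heights and equilibrium measures}\label{sec_prelim}
Fix a number field $K_0$ over which all the $f_i$ are defined. All fields of definition below contain $K_0$.

\subsection{Intersection numbers}
Let $\Lb_i$ be the line bundle $L_i=\mathcal O(1)$ on $\PP^1$ with the canonical adelic metric of $f_i$ \cite{Zh}. We use the same symbols for the pull-backs to $X$, and put $\Lb=\sum\Lb_i$. The height function of $\Lb_i$ is $\hh_{f_i}$. Moreover $f_i^*\Lb_i=d_i\Lb_i$, and $\Lb_i^2=0$ on $\PP^1$. For $V\subseteq X$ of dimension $r$ we set $h(V)=\Lb^{r+1}\cdot V$.

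\begin{proposition}\label{prop_int}
Let $W$ be a projective variety of dimension $r$. Let $\Mb_0,\dots,\Mb_r$ be sums of pull-backs of the $\Lb_i$ by morphisms $W\to\PP^1$.
\begin{itemize}
\item[i.] One has $\Mb_0\cdots\Mb_r\cdot W\geq0$.
\item[ii.] If $s\neq0$ is a section of $M_0$, then
\[
\Mb_1\cdots\Mb_r\cdot\gdiv s=\Mb_0\cdots\Mb_r\cdot W+\sum_v\int\log\|s\|_v\;c_1(\Mb_1)_v\cdots c_1(\Mb_r)_v,
\]
where the places $v$ are counted with their normalized weights.
\item[iii.] Every $V\subseteq X$ of dimension $r$ satisfies
\begin{equation}\label{eq_Zhang}
\frac{h(V)}{(r+1)\deg V}\leq\ess(V)\leq\frac{h(V)}{\deg V}.
\end{equation}
\item[iv.] An integrable adelic line bundle $\Mb$ of degree zero on a smooth projective curve has $\Mb^2\leq0$.
\end{itemize}
\end{proposition}
\begin{proof}
The first item holds because $\Lb_i$ is a uniform limit of nef models. The second is proved in \cite{CLT}. The third is \cite[Theorem 1.10]{Zh}, together with $\hh\geq0$. The fourth is the Hodge index theorem of Faltings and Hriljac, in the adelic form of \cite{YZ}.
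\end{proof}

\subsection{Equilibrium measures}
Let $\mu_i=c_1(\Lb_i)$ on $\PP^1(\C)$. Its restriction to the component indexed by $\sigma$ is the equilibrium measure of $f_i^\sigma$. It has no atoms and satisfies $f_i^*\mu_i=d_i\mu_i$. One can write $\mu_i=\omega+dd^cg_i$ with $g_i$ continuous. Being bounded and $\omega$-subharmonic, $g_i$ has finite energy.

For a closed point $z$ of a variety over $K_0$, let $\delta_z$ be the uniform probability measure on its complex points. We shall use three results.

\begin{theorem}\label{thm_known}
\begin{itemize}
\item[i.] \emph{(Lyubich \cite{Ly}, Freire--Lopes--Ma\~n\'e \cite{FLM}.)} If $a\in\PP^1(\Q)$ has infinite backward orbit under $f_i$, then $d_i^{-N}(f_i^N)^*\delta_a\to\mu_i$.
\item[ii.] \emph{(Yuan \cite{Yu}.)} Let $z_k$ be closed points of $\PP^1\times\PP^1$ whose heights for $(f_i,f_j)$ tend to $0$. Suppose that every proper Zariski closed set contains only finitely many terms of the sequence. Then $\delta_{z_k}\to\mu_i\otimes\mu_j$, the product being formed on each component.
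\item[iii.] \emph{(Przytycki--Urba\'nski--Zdunik \cite{PUZ}, Zdunik \cite{Zd}.)} Let $f$ be a non-exceptional complex rational map of degree at least two, with equilibrium measure $\mu$ and Lyapunov exponent $\lambda$. Under $\mu$, the variables $m^{-1/2}(\log\|(f^m)'\|-m\lambda)$ converge in law to a Gaussian of positive variance.
\end{itemize}
\end{theorem}

In \emph{iii}, the central limit theorem is in \cite{PUZ}. That the variance vanishes only for exceptional maps is proved in \cite{Zd}.

\begin{corollary}\label{cor_spread}
Fix $i\neq j$ and $A>1$. For integers $p,q\geq0$ consider the closed set
\[
\Sigma_{ij}(p,q;A)=\bigl\{(z,w): A^{-1}\|(f_j^q)'(w)\|\leq\|(f_i^p)'(z)\|\leq A\|(f_j^q)'(w)\|\bigr\}.
\]
Its measure for $\mu_i\otimes\mu_j$ tends to $0$ as $\min(p,q)\to\infty$.
\end{corollary}
\begin{proof}
By symmetry we may assume that $f_i$ is not exceptional, and then neither are its Galois conjugates. The limit law in Theorem \ref{thm_known} \emph{iii} is continuous, so the distribution functions converge uniformly. Hence the probability that $\log\|(f_i^p)'\|$ lies in an interval of length $2\log A$ tends to $0$, uniformly in the interval. Critical points have measure zero, so Fubini's theorem gives the claim.
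\end{proof}

\subsection{Three lemmas}
The first lemma produces fibres of small height.

\begin{lemma}\label{lem_slice}
Let $W,\Mb_1,\dots,\Mb_r$ be as in Proposition \ref{prop_int} and let $x:W\to\PP^1$ be non-constant. Put
\[
H(t)=\Mb_1\cdots\Mb_r\cdot x^*[t],\qquad H_*=\Mb_1\cdots\Mb_r\cdot x^*\Lb_i\cdot W.
\]
For $a$ as in Theorem \ref{thm_known} i, and counting preimages with multiplicity,
\[
\limsup_{N\to\infty}\;d_i^{-N}\sum_{f_i^N(t)=a}H(t)\leq H_*.
\]
In particular, for each $\eta>0$ there are infinitely many $t\in\PP^1(\Qb)$ with $H(t)\leq H_*+\eta$.
\end{lemma}
\begin{proof}
Let $s$ be a section of $\mathcal O(1)$ with divisor $[a]$. Its pull-back by $f_i^N\circ x$ is a section of $d_i^Nx^*\Lb_i$. At each place its norm is at most $\sup\|s\|_v$, which equals $1$ for almost all $v$. By Proposition \ref{prop_int} \emph{ii}, the sum is at most $d_i^NH_*+O(1)$.

The last assertion follows, because $H\geq0$ and any finite set carries a proportion $o(1)$ of the preimages.
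\end{proof}

\begin{notation}\label{not_curve}
Let $C$ be a smooth projective curve with non-constant maps $x_i:C\to\PP^1$ of degrees $D_i$. We set
\[
\ell_i=\frac{x_i^*\Lb_i}{D_i},\qquad \nu_i=c_1(\ell_i)=\frac{x_i^*\mu_i}{D_i},\qquad e_{ij}=\ell_i\cdot\ell_j.
\]
\end{notation}

Each $\nu_i$ is a probability measure on $C(\C)$ without atoms, and $e_{ij}\geq0=e_{ii}$. None of $\ell_i,\nu_i,e_{ij}$ changes when $x_i$ is replaced by $f_i^m\circ x_i$. For $i\neq j$, the inequalities \eqref{eq_Zhang} and the projection formula give
\begin{equation}\label{eq_pair}
\tfrac12\min(D_i,D_j)\,e_{ij}\leq\ess\bigl((x_i,x_j)(C)\bigr)\leq2\min(D_i,D_j)\,e_{ij}.
\end{equation}
Thus $(x_i,x_j)(C)$ is special if and only if $e_{ij}=0$.

\begin{lemma}\label{lem_Hodge}
Every smooth real function $\varphi$ on $C(\C)$ that is invariant under complex conjugation satisfies
\[
\Bigl|\int\varphi\,d\nu_i-\int\varphi\,d\nu_j\Bigr|^2\leq2e_{ij}\,\En(\varphi).
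\]
\end{lemma}
\begin{proof}
The class $\ell_i-\ell_j$ has degree zero and square $-2e_{ij}$. Multiply its archimedean metric by $\exp(-t\varphi)$. By Proposition \ref{prop_int} \emph{iv},
\[
-2e_{ij}+2t\int\varphi\,d(\nu_i-\nu_j)-t^2\En(\varphi)\leq0
\]
for all real $t$. The discriminant is therefore non-positive.
\end{proof}

The third lemma says that two coordinates of small height are almost independent, with finitely many exceptions.

\begin{lemma}\label{lem_indep}
Let $i\neq j$, and let $\Sigma\subset(\PP^1\times\PP^1)(\C)$ be closed with $(\mu_i\otimes\mu_j)(\Sigma)<\eta$. There are $\varepsilon_1>0$ and a finite set $\Y$ of special curves with the following property. Let $C,\ell_l,\nu_l$ be as in Notation \ref{not_curve}, for any index $l$. Let $y=(y_i,y_j):C\to\PP^1\times\PP^1$ have non-constant components. If
\[
\ell_l\cdot(y_i^*\Lb_i+y_j^*\Lb_j)\leq\varepsilon_1\quad\text{and}\quad y(C)\notin\Y,
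\]
then the interior $\Sigma^\circ$ of $\Sigma$ satisfies $\nu_l(y^{-1}\Sigma^\circ)\leq2\eta$.
\end{lemma}
\begin{proof}
There are $\varepsilon_0>0$ and a proper Zariski closed set $Y$ over $K_0$ such that $\delta_z(\Sigma)<\eta$ for all $z\notin Y$ of height at most $\varepsilon_0$. Otherwise, as there are only countably many $Y$, we could build a sequence contradicting Theorem \ref{thm_known} \emph{ii}.

Let $\Y$ be the set of special curves contained in $Y$. Take $\varepsilon_1<\eta\varepsilon_0$, and also smaller than the essential minimum of every non-special curve in $Y$ that dominates both factors.

Choose $a\in\PP^1(\Q)$ with infinite backward orbit under $f_l$. Let $\rho_N$ be the probability measure defined by the zero-cycle $(f_l^N\circ x_l)^*[a]$. Then $\rho_N\to\nu_l$, so every finite set has $\rho_N$-measure $o(1)$. By Lemma \ref{lem_slice}, the mean of $\hh\circ y$ over this cycle is at most $\varepsilon_1+o(1)$. It follows that $\ess(y(C))\leq\varepsilon_1$. Since $y(C)\notin\Y$, the curve $y(C)$ is not contained in $Y$, and $y^{-1}(Y)$ is finite.

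By Markov's inequality, the points of the cycle with $\hh\circ y>\varepsilon_0$ have total weight at most $\eta+o(1)$. Hence $\rho_N(y^{-1}\Sigma)\leq2\eta+o(1)$. As $y^{-1}\Sigma^\circ$ is open, we may pass to the limit.
\end{proof}

\section{Linear relations among differentials}\label{sec_relations}
\subsection{Statement of the theorem and consequences}
Let $C,x_1,\dots,x_n$ be as in Notation \ref{not_curve}.

\begin{definition}
A \emph{relation} consists of a line bundle $M$ on $C$ and morphisms $\xi_i:M\to x_i^*\Omega$, not all zero, whose composites with the natural maps $x_i^*\Omega\to\Omega_C$ add up to zero. Its \emph{support} is $I=\{i:\xi_i\neq0\}$ and its \emph{degree} is $\Delta=-\deg M$.
\end{definition}

Since $dx_i\neq0$, the support has at least two elements. For $i\in I$, the effective divisor $\gdiv\xi_i$ has degree $\Delta-2D_i$. In particular $\Delta\geq2D_i$.

\begin{theorem}\label{thm_core}
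There are constants $\varepsilon,\Gamma>0$ and finite sets $\Y_{ij}$ of special curves, depending only on $f_1,\dots,f_n$, with the following property. Suppose that $C$ carries a relation of support $I$ and degree $\Delta$, and that
\[
e_{ij}\leq\varepsilon/\Delta\qquad\text{for all }i,j\in I.
\]
Then there are $i<j$ in $I$ and integers $m_i,m_j\geq0$, with $d_i^{m_i},d_j^{m_j}\leq\Gamma\Delta$, such that
\[
(f_i^{m_i}\circ x_i,\;f_j^{m_j}\circ x_j)(C)\in\Y_{ij}.
\]
In particular $(x_i,x_j)(C)$ is special.
\end{theorem}

The proof occupies \S\ref{sec_cutoff} and \S\ref{sec_coreproof}. We first apply the theorem to a curve $V\subset\PP^1\times\PP^1$ dominating both factors, with normalization $C$ of genus $g$. The kernel of $x_1^*\Omega\oplus x_2^*\Omega\to\Omega_C$ is a relation. The image of this map has degree at most $2g-2$, so
\begin{equation}\label{eq_Delta}
\Delta\leq2(g+D_1+D_2)\leq4D_1D_2.
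\end{equation}
The second inequality comes from $g\leq(D_1-1)(D_2-1)$.

\begin{proof}[Proof of Theorem \ref{thm_genus}]
If $V$ is not special, then $e_{12}>\varepsilon/\Delta$. Combine this with \eqref{eq_pair} and \eqref{eq_Delta}.
\end{proof}

\begin{corollary}\label{cor_plane}
i. Every transverse curve $V\subset\PP^1\times\PP^1$ has $\Lb_1\cdot\Lb_2\cdot V\geq\varepsilon/4$.\\
ii. There are only finitely many special curves of any given degree.
\end{corollary}
\begin{proof}
For \emph{i}, use $\Lb_1\cdot\Lb_2\cdot V=D_1D_2e_{12}$ and \eqref{eq_Delta}. For \emph{ii}, a special curve has $e_{12}=0$, and $\Delta$ is bounded in terms of its degree. So it is a component of the preimage of a member of $\Y_{12}$ under one of finitely many finite maps.
\end{proof}

\subsection{Construction of cut-off functions}\label{sec_cutoff}
Fix a relation of support $I$ and degree $\Delta$, and a number field over which everything is defined. Fix also real numbers $\Lambda\geq\Delta$ and $R\geq1$. The implied constants below are independent of all these data.

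We first iterate until all coordinates have about the same degree. For $i\in I$ let $m_i$ be the least integer with $E_i:=d_i^{m_i}D_i\geq\Lambda$. Since $D_i<\Lambda$, we have $m_i\geq1$ and
\begin{equation}\label{eq_E}
\Lambda\leq E_i<d_i\Lambda.
\end{equation}
The map $y_i=f_i^{m_i}\circ x_i$ has degree $E_i$. Give $M$ any smooth hermitian metric, and set
\[
a_i=\frac{\|\xi_i\|}{\|(f_i^{m_i})'\|\circ x_i},\qquad u_{ij}=\log\frac{a_i}{a_j}\qquad(i,j\in I).
\]
The function $u_{ij}$ does not depend on the metric on $M$ and is invariant under complex conjugation. In a local coordinate $z$ centred at any point, it is an integer multiple of $\log|z|$ plus a smooth function.

Evaluate the relation on a tangent vector $v$ of $C$. Away from a finite set, the chain rule gives
\begin{equation}\label{eq_triangle}
a_i\,\|dy_i(v)\|\leq\sum_{j\in I\setminus\{i\}}a_j\,\|dy_j(v)\|.
\end{equation}

Choose once and for all a smooth $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
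\[
\varphi_i=\prod_{j\in I\setminus\{i\}}\chi(u_{ij}/R).
\]
Each factor is constant near the singularities of $u_{ij}$. Thus $\varphi_i$ is smooth on all of $C(\C)$.

\begin{lemma}\label{lem_energy}
One has $\En(\varphi_i)\prec\Lambda/R$.
\end{lemma}
\begin{proof}
The function $a_i$ is the norm of a rational section of $M^{-1}\otimes y_i^*\Omega$. Its divisor is $\gdiv\xi_i-Q_i$, where $Q_i$ is the pull-back by $x_i$ of the ramification divisor of $f_i^{m_i}$. We have $\deg Q_i=2E_i-2D_i$. The Poincar\'e--Lelong formula gives the equality of currents
\[
dd^cu_{ij}=[\gdiv\xi_i]-[\gdiv\xi_j]-[Q_i]+[Q_j]+2y_i^*\omega-2y_j^*\omega.
\]
This signed measure has total mass at most $2\Delta+4E_i+4E_j\prec\Lambda$.

Put $\Psi(s)=R^{-2}\int_{-\infty}^s\chi'(t/R)^2dt$, so that $0\leq\Psi\prec1/R$. The function $\Psi(u_{ij})$ is smooth on $C(\C)$, and
\[
\En\bigl(\chi(u_{ij}/R)\bigr)=\int d\Psi(u_{ij})\wedge d^cu_{ij}=-\int\Psi(u_{ij})\,dd^cu_{ij}\prec\frac\Lambda R.
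\]
Since $0\leq\chi\leq1$, the Leibniz rule gives the bound for the product.
\end{proof}

\begin{proposition}\label{prop_small}
Let $e_I=\max_{i,j\in I}e_{ij}$. For all $i,l\in I$,
\[
\int\varphi_i\,d\nu_l\leq c_0\bigl(R^{-1/2}+(\Lambda e_I)^{1/2}\bigr),
\]
where $c_0$ depends only on $f_1,\dots,f_n$.
\end{proposition}
\begin{proof}
We pass from a smooth measure to $\nu_i$, and then to $\nu_l$.

\emph{Step 1.} Where $\varphi_i\neq0$ we have $a_j\leq\exp(-R)a_i$ for all $j\in I\setminus\{i\}$. By \eqref{eq_triangle} and the Cauchy--Schwarz inequality,
\[
\varphi_i\,y_i^*\omega\leq n\exp(-2R)\sum_{j\in I\setminus\{i\}}y_j^*\omega.
\]
Integrating and using \eqref{eq_E}, we find $E_i^{-1}\int\varphi_i\,y_i^*\omega\prec\exp(-2R)\leq R^{-1/2}$.

\emph{Step 2.} We have $E_i\nu_i=y_i^*\omega+dd^c(g_i\circ y_i)$ and $\En(g_i\circ y_i)=E_i\En(g_i)$. An integration by parts and Lemma \ref{lem_energy} yield
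\[
\Bigl|\int\varphi_i\,d\nu_i-\frac1{E_i}\int\varphi_i\,y_i^*\omega\Bigr|\leq\frac{\bigl(\En(\varphi_i)\,E_i\En(g_i)\bigr)^{1/2}}{E_i}\prec R^{-1/2}.
\]

\emph{Step 3.} By Lemmas \ref{lem_Hodge} and \ref{lem_energy}, $\bigl|\int\varphi_i\,d(\nu_l-\nu_i)\bigr|\prec(\Lambda e_I)^{1/2}$.

Adding the three estimates proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm_core}}\label{sec_coreproof}
\emph{Choice of the constants.} Put $T=\binom n2$, $d=\max_id_i$ and $\eta=1/(4T(T+1)^2)$. First choose $R\geq1$ with
\[
n(T+1)c_0R^{-1/2}\leq\tfrac14.
\]
Write $\Sigma_{ij}(p,q)=\Sigma_{ij}(p,q;\exp(5R))$. By Corollary \ref{cor_spread} there is $p_0\geq1$ such that these sets have measure less than $\eta$ whenever $p,q\geq p_0$. Put
\[
B=d^{\,p_0+1},\qquad\Gamma=dB^T.
\]
Apply Lemma \ref{lem_indep} to the finitely many sets $\Sigma_{ij}(p,q)$ with $i<j$, with $p,q\geq p_0$ and with $d_i^p,d_j^q\leq\Gamma$. Let $\varepsilon_1$ be the least of the resulting constants. For each pair $i<j$, let $\Y_{ij}$ be the union of the resulting sets of special curves. Finally choose $\varepsilon>0$ with
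\[
2\Gamma\varepsilon\leq\varepsilon_1,\qquad n(T+1)c_0(B^T\varepsilon)^{1/2}\leq\tfrac14.
\]

\emph{A sequence of scales.} Take a relation with $e_I\leq\varepsilon/\Delta$, and suppose that the conclusion of the theorem fails. Fix $l\in I$ and write $\nu=\nu_l$. For $t=0,\dots,T$, carry out the construction of \S\ref{sec_cutoff} with $\Lambda=B^t\Delta$, and mark the resulting objects with a superscript $(t)$. By Proposition \ref{prop_small},
\[
\sum_{t=0}^T\sum_{i\in I}\int\varphi_i^{(t)}d\nu\leq\tfrac12.
\]
Let $G$ be the set of points at which no $\xi_i$ with $i\in I$ vanishes, every $a_i^{(t)}$ is finite, and every $\varphi_i^{(t)}$ is less than $1$. The first two conditions remove a finite set, so $\nu(G)\geq\frac12$.

Consider a point of $G$ and a value of $t$. Choose $i$ for which $a_i^{(t)}$ is largest. Since $\varphi_i^{(t)}<1$, there is $j\neq i$ with $0\leq u_{ij}^{(t)}<2R$. There are $T+1$ values of $t$ and at most $T$ pairs $\{i,j\}$. Hence there are $i<j$ in $I$ and $s<t$ such that, at our point,
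\[
\bigl|u_{ij}^{(s)}-u_{ij}^{(t)}\bigr|<4R.
\]
Put $p=m_i^{(t)}-m_i^{(s)}$ and $q=m_j^{(t)}-m_j^{(s)}$. The norms of $\xi_i$ and $\xi_j$ cancel in the difference, and the chain rule leaves
\[
u_{ij}^{(s)}-u_{ij}^{(t)}=\log\|(f_i^p)'\|\circ y_i^{(s)}-\log\|(f_j^q)'\|\circ y_j^{(s)}.
\]
Therefore $G$ is covered by the sets
\begin{equation}\label{eq_cover}
(y_i^{(s)},y_j^{(s)})^{-1}\bigl(\Sigma_{ij}(p,q)^\circ\bigr),
\end{equation}
indexed by $i<j$ and $s<t$. There are at most $T(T+1)^2/2$ of them.

\emph{Independence.} We check that Lemma \ref{lem_indep} applies to each of these sets. By \eqref{eq_E}, the number $d_i^p=E_i^{(t)}/E_i^{(s)}$ lies between $B/d$ and $\Gamma$. So $p\geq p_0$ and $d_i^p\leq\Gamma$, and likewise for $q$. Since $E_i^{(s)},E_j^{(s)}\leq\Gamma\Delta$, we have
\[
\ell_l\cdot\bigl((y_i^{(s)})^*\Lb_i+(y_j^{(s)})^*\Lb_j\bigr)=E_i^{(s)}e_{li}+E_j^{(s)}e_{lj}\leq2\Gamma\varepsilon\leq\varepsilon_1.
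\]
The same bound on the degrees, and our assumption that the theorem fails, show that $(y_i^{(s)},y_j^{(s)})(C)\notin\Y_{ij}$.

Each set \eqref{eq_cover} thus has $\nu$-measure at most $2\eta$. This gives $\nu(G)\leq\frac14$, a contradiction.

The last assertion of the theorem holds because $e_{ij}$ is unchanged by iteration, and vanishes exactly for special curves.\qed

\section{Proof of the main theorem}\label{sec_main}
For $J\subseteq\{1,\dots,n\}$ let $\pi_J$ be the projection to the factors indexed by $J$. Since the $\hh_{f_i}$ are non-negative,
\begin{equation}\label{eq_proj}
\ess(V)\geq\ess(\pi_JV).
\end{equation}
We prove that every transverse $V$ of codimension $k\geq0$ satisfies
\begin{equation}\label{eq_goal}
1\prec\ess(V)^k\deg V.
\end{equation}
For $k=0$ we read $\ess(V)^0=1$, and there is nothing to show. The proof is by induction on $\dim V$, for all subfamilies of $f_1,\dots,f_n$ at once.

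\subsection{Curves}
Let $n\geq2$ and let $V\subset X$ be a curve on which no coordinate is constant. Let $\iota=(x_1,\dots,x_n):C\to X$ be its normalization. Number the coordinates so that $D_1\leq\dots\leq D_n$. The conormal bundle
\[
\N=\ker\Bigl(\iota^*\Omega_X=\bigoplus_ix_i^*\Omega\longrightarrow\Omega_C\Bigr)
\]
has rank $n-1$. Let $-\lambda_1\geq\dots\geq-\lambda_{n-1}$ be its Harder--Narasimhan slopes, each repeated according to the rank of its graded piece. All the $\lambda_k$ are positive, because $\N$ lies in a sum of line bundles of negative degree. The following inequality is proved in the Appendix.

\begin{proposition}\label{prop_conormal}
One has $\lambda_1\cdots\lambda_{n-1}\leq n^nD_1\cdots D_n$.
\end{proposition}

Each slope yields a relation that avoids the coordinates of lowest degree.

\begin{lemma}\label{lem_elim}
For $1\leq k\leq n-1$, the curve $C$ carries a relation of degree at most $n\lambda_k$ with support in $\{k,\dots,n\}$.
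\end{lemma}
\begin{proof}
Let $\mathcal K_0$ be the smallest step of the Harder--Narasimhan filtration of rank at least $k$. Its slopes are at least $-\lambda_k$, so $\deg\mathcal K_0\geq-n\lambda_k$. Define successively
\[
\mathcal K_i=\ker(\mathcal K_{i-1}\to x_i^*\Omega).
\]
The image of each of these maps is zero or a line bundle of negative degree. So at each step the rank drops by at most one and the degree does not decrease. In particular $\mathcal K_{k-1}\neq0$, while $\mathcal K_n=0$. The last non-zero $\mathcal K_i$ has rank one and is the required relation.
\end{proof}

Now let $V$ be transverse. Apply Theorem \ref{thm_core} to the relation of Lemma \ref{lem_elim}. There must be distinct $i,j\geq k$ with $e_{ij}>\varepsilon/(n\lambda_k)$. By \eqref{eq_proj} and \eqref{eq_pair},
\[
\ess(V)\geq\frac{\varepsilon}{2n}\,\frac{D_k}{\lambda_k}\qquad(1\leq k\leq n-1).
\]
Multiply these inequalities and use Proposition \ref{prop_conormal}:
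\[
\ess(V)^{n-1}\geq\Bigl(\frac\varepsilon{2n}\Bigr)^{n-1}\frac{1}{n^nD_n}.
\]
As $D_n\leq\deg V$, this is \eqref{eq_goal} for curves.

\subsection{Subvarieties of higher dimension}
\begin{lemma}\label{lem_degree}
Suppose that $Z=\pi_J(V)$ is a curve. If $V'\subset V$ is a subvariety of codimension one lying in a fibre of $\pi_J$, then $\deg Z\cdot\deg V'\leq\deg V$. In particular $\deg Z\leq\deg V$.
\end{lemma}
\begin{proof}
Let $r=\dim V$, and consider the induced map of normalizations $\widetilde V\to\widetilde Z$. On $\widetilde V$, the class $\sum_{i\in J}L_i$ is numerically equivalent to $\deg Z$ times any fibre. Some fibre has a component mapping onto $V'$. Since the $L_i$ are nef,
\[
\deg V\geq L^{r-1}\cdot\sum_{i\in J}L_i\cdot V\geq\deg Z\cdot\deg V'.\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $V$ be transverse, of dimension $r\geq2$ and codimension $k$. Choose $j$ with
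\[
L^{r-1}\cdot L_j\cdot V\geq\frac{\deg V}{n}.
\]
The left side is the degree of the fibre cycle $V_t=x_j^*[t]$ of $V$. Let $J$ be the set of $i$ such that $x_i$ is algebraic over $\Qb(x_j)$ in the function field of $V$. Then $Z=\pi_J(V)$ is a transverse curve, of codimension $k_1=|J|-1$ in $(\PP^1)^J$. Every component of $V_t$ has the form $\{b\}\times W$, where $W$ has dimension $r-1$ and codimension $k_2=k-k_1$ in the product of the remaining factors.

\emph{Step 1.} For all but finitely many $t$, each such $W$ is transverse. Indeed, let $\alpha\notin J$. The map $(x_j,x_\alpha):V\to\PP^1\times\PP^1$ is surjective, so it contracts only finitely many prime divisors of $V$ to points. This rules out constant coordinates.

Next suppose that $\pi_{\{\alpha,\beta\}}(W)$ is a special curve $Y$. By Lemma \ref{lem_degree}, $\deg Y\leq\deg W\leq\deg V$. Corollary \ref{cor_plane} \emph{ii} leaves finitely many possibilities for $Y$. Since $V$ is transverse, the preimage in $V$ of each of them is a proper closed subset, and so contains finitely many prime divisors.

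\emph{Step 2.} Let $\eta>0$. By Lemma \ref{lem_slice} and Proposition \ref{prop_int} \emph{i}, we can choose $t$ outside the finite set of Step 1 with
\[
h(V_t)\leq\Lb^r\cdot\Lb_j\cdot V+\eta\leq h(V)+\eta.
\]
Some component $V'=\{b\}\times W$ of $V_t$ has $h(V')/\deg V'\leq h(V_t)/\deg V_t$. Applying \eqref{eq_Zhang} twice, we obtain
\[
\ess(W)\leq\ess(V')\leq\frac{n(h(V)+\eta)}{\deg V}\leq n(r+1)\ess(V)+n\eta.
\]

\emph{Step 3.} By \eqref{eq_proj}, Lemma \ref{lem_degree} and Step 2,
\[
\ess(V)^{k_1}\bigl(n(r+1)\ess(V)+n\eta\bigr)^{k_2}\deg V\geq\bigl(\ess(Z)^{k_1}\deg Z\bigr)\bigl(\ess(W)^{k_2}\deg W\bigr).
\]
By induction, the right side is bounded below by a positive constant depending only on the maps. Letting $\eta\to0$ gives \eqref{eq_goal}.
\end{proof}

\section{Examples and applications}\label{sec_examples}
\subsection{Optimality}\label{sec_sharp}
Fix a transverse $V$ of codimension $k\geq1$. For $S\geq1$, choose $m_i$ with $S\leq d_i^{m_i}<d_iS$, and put $\Phi=(f_1^{m_1},\dots,f_n^{m_n})$. Let $V_S$ be a component of $\Phi^{-1}(V)$.

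Since $\Phi$ is finite and flat, $V_S$ maps onto $V$, and hence is transverse. From $\hh\circ\Phi\geq S\hh$ we get $\ess(V_S)\leq\ess(V)/S$. The projection formula gives $\deg V_S\prec S^k\deg V$. Thus
\[
\ess(V_S)\,(\deg V_S)^{1/k}\prec\ess(V)\,(\deg V)^{1/k}.
\]
As $\ess(V_S)\to0$, Theorem \ref{main} forces $\deg V_S\to\infty$. So only the constant in that theorem can be improved.

\subsection{Rational curves}
Let $p,q\in\Qb(t)$ be non-constant and of the same degree, and suppose that they parametrize a non-special curve. This curve has $g=0$ and $D_1=D_2$. By Theorem \ref{thm_genus}, all but finitely many $t\in\Qb$ satisfy
\[
\hh_{f_1}(p(t))+\hh_{f_2}(q(t))\geq c.
\]
Here $c=c(f_1,f_2)>0$ is independent of $p$, of $q$ and of their degree.

\subsection{Dynamical Mahler measures}
Take $f_1=\dots=f_n=f$ non-exceptional. For a divisor $V$ on $(\PP^1)^n$ put
\[
m(V)=\Lb_1\cdots\Lb_n\cdot V.
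\]
Let $\varepsilon$ be the constant of Theorem \ref{thm_core} for the pair $(f,f)$.

\begin{proposition}\label{prop_hyper}
Let $n\geq2$ and let $V\subset(\PP^1)^n$ be an irreducible hypersurface whose equation involves all $n$ variables. If $n=2$, assume that $V$ is not special. Then $m(V)\geq\varepsilon/4$.
\end{proposition}
\begin{proof}
The case $n=2$ is Corollary \ref{cor_plane} \emph{i}. Let $n\geq3$, and view the fibre $V_t$ of $V$ over $x_n=t$ as a non-zero effective divisor on $(\PP^1)^{n-1}$.

The projection forgetting $x_i$ is generically finite on $V$, so it contracts only finitely many divisors. Hence, for all but finitely many $t$, every component of $V_t$ involves all $n-1$ variables.

If $n=3$, these components are curves of bounded degree, and $V$ dominates the product of the first two factors. By Corollary \ref{cor_plane} \emph{ii}, only finitely many $V_t$ then have a special component.

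By induction, $m(V_t)\geq\varepsilon/4$ for all but finitely many $t$. Lemma \ref{lem_slice} now gives $m(V)\geq\varepsilon/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_Lehmer}]
We may assume that $P$ involves all $n$ variables. Regard it as a section of $\mathcal O(b_1,\dots,b_n)$, where $b_i$ is its degree in $z_i$, and apply Proposition \ref{prop_int} \emph{ii}.

The global term $\Lb_1\cdots\Lb_n\cdot\sum b_i\Lb_i$ vanishes, because $\Lb_i^2=0$ on $\PP^1$. Since $f$ is monic with integer coefficients, the term at a prime is the logarithm of the Gauss norm of $P$. This is zero, as $P$ is primitive. At infinity the canonical metric is given by the escape rate of $f$, which vanishes on the support of $\mu_f$. Hence
\[
m_f(P)=m(\gdiv P).
\]

The components of $\gdiv P$ over $\Qb$ are Galois conjugate. So each involves all the variables, and for $n=2$ either all of them are special or none is. If they are special, $m_f(P)=0$ by \eqref{eq_pair}. In every other case Proposition \ref{prop_hyper} gives $m_f(P)\geq\varepsilon/4$.
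\end{proof}

\section{Appendix}
\begin{proof}[Proof of Proposition \ref{prop_conormal}]
Put $\Pi=D_1\cdots D_n$ and $A=\mathcal O(\Pi/D_1,\dots,\Pi/D_n)$. Then
\[
\deg\iota^*A=n\Pi,\qquad h^0(X,A^m)\geq m^n\Pi^{n-1}.
\]
Filter $H^0(X,A^m)$ by the order of vanishing at the generic point of $V$. Take a section of order at least $s$. Its $(s-1)$-jet, pulled back to $C$, vanishes generically and therefore everywhere. Its $s$-jet thus defines a section of $\iota^*(\Sym^s\Omega_X\otimes A^m)$.

This section lies in the subbundle $\Sym^s\N\otimes\iota^*A^m$, because it does so generically. It is zero exactly when the order is at least $s+1$. Consequently
\begin{equation}\label{eq_jets}
m^n\Pi^{n-1}\leq\sum_{s\geq0}h^0(C,\Sym^s\N\otimes\iota^*A^m).
\end{equation}

In characteristic zero, tensor products and symmetric powers of semistable bundles on a curve are semistable \cite[\S6.4]{La}. The Harder--Narasimhan filtration of $\N$ therefore induces a filtration of $\Sym^s\N\otimes\iota^*A^m$ with semistable quotients. Their slopes, repeated according to rank, are the numbers
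\[
mn\Pi-\sum_k\alpha_k\lambda_k,\qquad\alpha\in\Z_{\geq0}^{n-1},\quad\sum_k\alpha_k=s.
\]

A semistable bundle of negative slope has no sections. One of slope $\theta\geq0$ and rank $\rho$ has at most $\rho(\theta+1)$ independent sections, as one sees by twisting down by $\lfloor\theta\rfloor+1$ points. So only the $\alpha$ with $\alpha_k\leq mn\Pi/\lambda_k$ for all $k$ contribute to \eqref{eq_jets}, and
\[
m^n\Pi^{n-1}\leq(mn\Pi+1)\prod_{k=1}^{n-1}\Bigl(\frac{mn\Pi}{\lambda_k}+1\Bigr).
\]
Divide by $m^n$ and let $m\to\infty$. This gives $\lambda_1\cdots\lambda_{n-1}\leq n^n\Pi$.
\end{proof}

\end{document}
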